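\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Ex}{Example}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathbb{#1}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\chf}{\mathbf{1}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\LF}{L(\mathbb{F}_\infty)}

\title{Free martingales and their filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when two free L\'evy processes generate isomorphic filtrations. The number of semicircular components and the jump algebra with its trace form a complete invariant. Next, we show that the dimension of a free Brownian filtration can increase on passing to an immersed subfiltration, and that filtrations of non-integer dimension exist. Finally, we consider the stationary liberation process of a tracial von Neumann algebra $P$. Every martingale of its filtration is an integral against a single free Brownian motion, but the filtration is generated by a free Brownian motion if and only if $P$ is amenable. If $P$ is a non-amenable factor, the filtration determines $P$. It follows that Vershik's lacunary isomorphism theorem is false in free probability.
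\end{abstract}

\maketitle

\section{Introduction}

The martingales of a process depend only on its filtration, and in classical probability much is known about what the filtration retains. Brownian filtrations are distinguished by their dimension \cite{DV}. A filtration in which every martingale is an integral against one Brownian motion need not be generated by any Brownian motion \cite{DFST,Tsi}. Such examples are delicate: the obvious candidates, stationary Brownian motions on compact manifolds, do generate Brownian filtrations after a change of time \cite{ES1,Arn}. Behind these results is Vershik's theory of decreasing sequences of $\sigma$-fields \cite{Ver,ES2}.

Anshelevich \cite{Ans} described the polynomial martingales of a free L\'evy process, and found the free Meixner processes by asking for orthogonal ones of Sheffer type. In this paper we ask what is determined by the collection of \emph{all} martingales, and which filtrations come from free L\'evy processes. The individual algebras say very little. By Yang \cite{Yang}, the algebra $\mc{A}_t$ generated up to time $t$ by a non-deterministic self-adjoint free L\'evy process is an interpolated free group factor once $t$ is large, and these factors are now known to be all isomorphic \cite{OAI}. If the process has a semicircular part or an infinite L\'evy measure, every finite chain $\mc{A}_{t_1} \subset \dots \subset \mc{A}_{t_n}$ is isomorphic to the corresponding Brownian chain.

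In the first part of the paper we show that the continuous filtration, in contrast, is rigid. A tracial free L\'evy process in any number of variables is built from $d$ free Brownian motions and a free Poisson noise over a semifinite algebra $(N, \varphi)$. Theorem~\ref{Thm:Levy} says that $d$ and the isomorphism class of $(N,\varphi)$ form a complete invariant of the filtration, and can be recovered from any interval of time. For a single process, the invariant consists of the presence of a semicircular part and the L\'evy measure regarded as an abstract measure. The closest earlier work is by K\"ostler and Speicher \cite{KS}. They posed the isomorphism problem for noncommutative white noises and separated the $q$-Brownian motions, for isomorphisms that preserve the algebra of \emph{every interval}. Such maps preserve the first chaos. An isomorphism of filtrations need not, so a different invariant is required. Margetts and Srinivasan \cite{MS} used It\^o integrals in the related problem of cocycle conjugacy of free flows.

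The second part contains two facts about the dimension which have no classical counterpart. The filtration of infinitely many free Brownian motions is immersed in that of one (Theorem~\ref{Thm:Immersion}), and every real number $r \geq 1$ occurs as a dimension (Proposition~\ref{Prop:Real}).

The third part concerns filtrations that cannot be told from the Brownian one by their martingale representation. Let $P$ be a tracial algebra, and rotate it by a free unitary Brownian motion that has been running since the infinite past. This is the stationary version of Voiculescu's liberation process \cite{Voi}, and it solves a linear free stochastic differential equation. Theorem~\ref{Thm:Liberation} says that the resulting filtration is Brownian exactly when $P$ is amenable, and that it remembers $P$ when $P$ is a non-amenable factor. In the non-amenable case the obstruction persists along every sequence of times tending to zero. By Vershik's lacunary theorem, this cannot happen in classical probability.

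\section{Preliminaries}

\subsection{Filtrations}

All von Neumann algebras have separable predual. A \emph{tracial algebra} is one with a fixed faithful normal tracial state $\tau$, and embeddings of tracial algebras preserve $\tau$. Inner products are linear in the second variable. We write $E_B$ for the conditional expectation onto $B$.

A \emph{filtration} is an increasing family $\mc{F} = (\mc{F}_t)_{t \geq 0}$ of von Neumann subalgebras which generate a tracial algebra $\mc{F}_\infty$. We abbreviate $E_{\mc{F}_t}$ to $E_t$. An \emph{immersion} of $\mc{F}$ in $\mc{F}'$ is an embedding $\theta: \mc{F}_\infty \to \mc{F}'_\infty$ with $\theta E_t = E'_t \theta$ for all $t$. Thus $\theta$ takes martingales to martingales. A surjective immersion is an \emph{isomorphism}. Two filtrations are isomorphic \emph{on $[s,T]$} if some isomorphism $\mc{F}_T \to \mc{F}'_T$ maps $\mc{F}_t$ onto $\mc{F}'_t$ for all $t \in [s,T]$.

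If $\{a_1, a_2\}$ is free from $\{b_1, b_2\}$, then
\begin{multline}
\label{Four}
\tau(a_1 b_1 a_2 b_2) = \tau(a_1 a_2) \tau(b_1) \tau(b_2) + \tau(a_1) \tau(a_2) \tau(b_1 b_2) \\
- \tau(a_1) \tau(a_2) \tau(b_1) \tau(b_2).
\end{multline}
See \cite{NS} for this and the other basic facts about freeness.

\subsection{Free L\'evy noises}

A \emph{noise type} is a triple $\nn = (d, N, \varphi)$, where $d \in \{0, 1, \dots, \infty\}$ and $N$ is a von Neumann algebra, possibly zero, with a faithful normal semifinite trace $\varphi$. Two types are \emph{isomorphic} if $d = d'$ and there is a trace-preserving isomorphism $N \to N'$. Let $K$ be the complexification of a real Hilbert space of dimension $d$, and put
\[
H = K \oplus L^2(N, \varphi), \qquad \mathfrak{D} = K \oplus (N \cap L^2(N, \varphi)).
\]
Then $\mathfrak{D}$ is a $*$-algebra with the product $(k,y)(k',y') = (0, y y')$, and it acts on $H$ by left multiplication. For $h \in \mathfrak{D}$ and a bounded interval $J = (s,t]$, define an operator on the full Fock space of $L^2(\mf{R}_+) \otimes H$ by
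\[
X_J(h) = \ell(\chf_J \otimes h) + \ell(\chf_J \otimes h^*)^* + \Lambda(\chf_J \otimes h).
\]
Here $\ell$ is the creation operator, while $\Lambda(\chf_J \otimes h)$ multiplies the first tensor factor by $\chf_J \otimes h$ and kills the vacuum $\Omega$. This is the standard model of a tracial free L\'evy process \cite{GSS,Yang}. The operators are centered, and for $n \geq 2$ their free cumulants are
\[
r_n(X_{J_1}(h_1), \dots, X_{J_n}(h_n)) = |J_1 \cap \dots \cap J_n| \, \ip{h_1^*}{h_2 \cdots h_n}.
\]
So the vacuum state is a trace, and disjoint intervals give free families. For pairwise disjoint $J_i$,
\begin{equation}
\label{Words}
X_{J_1}(h_1) \cdots X_{J_n}(h_n) \Omega = (\chf_{J_1} \otimes h_1) \otimes \dots \otimes (\chf_{J_n} \otimes h_n).
\end{equation}
Together with $\Omega$ these vectors are total, because diagonals have measure zero. Hence $\Omega$ is cyclic and the trace is faithful.

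Let $\mc{A}_J$ be generated by the $X_{J'}(h)$ with $J' \subset J$, and let $\mc{A}_t = \mc{A}_{(0,t]}$. We call $\mc{A}(\nn) = (\mc{A}_t)$ the \emph{free L\'evy filtration} of type $\nn$. Note that $\mc{A}_t$ is generated by the $\mc{A}_s$, $s < t$, and also by the $\mc{A}_{(s,t]}$, $s > 0$. For $N = 0$ we get the \emph{Brownian filtration of dimension $d$}. In dimension one we write $S_J$ for the increments; then $\mc{A}_J \cong \LF$.

\subsection{Subalgebras of free products}

Let $Q, B \subset M$ be tracial algebras. Following \cite{OP}, $Q$ is \emph{amenable relative to $B$} if the basic construction $\langle M, e_B \rangle$ has a $Q$-central state whose restriction to $M$ is $\tau$. For $B = \mf{C}$ this is amenability of $Q$. By Connes' theorem \cite{Con}, an amenable tracial algebra is generated by an increasing sequence of finite-dimensional unital subalgebras.

Following \cite{Popa}, we write $Q \prec B$ if there are projections $q \in Q$, $p \in B$, a unital normal homomorphism $\psi: qQq \to pBp$, and a non-zero partial isometry $v \in pMq$ with $\psi(x) v = v x$ for $x \in qQq$. We use two results about a free product $M = M_1 * M_2$.

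\begin{enumerate}
\item[(A)] \cite[Theorem 1.1]{IPP} If $p \in M_1$ is a projection and $Q \subset p M_1 p$ is diffuse, then $Q' \cap pMp \subset p M_1 p$. If $M_1$ is diffuse and a unitary $w \in M$ satisfies $w M_1 w^* \subset M_1$, then $w \in M_1$.
\item[(B)] \cite[Section 2]{Ioa} If a subfactor $Q \subset M$ with $Q' \cap M = \mf{C}$ is amenable relative to $M_1$, then $Q$ is amenable or $Q \prec M_1$.
\end{enumerate}

\section{Free L\'evy filtrations}

In this section we fix a noise type $\nn$, a tracial algebra $B$ and $T > 0$, and put $\mc{F}_t = B * \mc{A}_t$. The points $k T 2^{-n}$ will be called dyadic.

\subsection{Martingale representation}

Let
\[
\mc{T}_t = L^2(\mc{F}_t) \otimes H \otimes L^2(\mc{F}_t), \qquad \mc{T} = \int_{[0,T]}^{\oplus} \mc{T}_t \, dt.
\]
The space $\mc{T}_t$ is an $\mc{F}_t$-bimodule through its outer factors. Let $\mc{T}^0_t$ be the algebraic tensor product of $\mc{F}_t$, $\mathfrak{D}$ and $\mc{F}_t$. A \emph{simple} element of $\mc{T}$ is a finite sum of terms $\chf_{(s,t]} \zeta$ with $s < t$ dyadic and $\zeta \in \mc{T}^0_s$. Simple elements are dense, since $\bigcup_{s<t} \mc{T}^0_s$ is dense in $\mc{T}_t$. For free Brownian motion the following statement is due to Biane and Speicher \cite{BS}.

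\begin{Prop}
\label{Prop:Rep}
The formula $\II(\chf_{(s,t]} \, a \otimes h \otimes b) = a X_{(s,t]}(h) b$ defines a unitary
\[
\II: \mc{T} \to L^2(\mc{F}_T) \ominus L^2(B).
\]
It satisfies $E_t \II(\xi) = \II(\chf_{[0,t]} \xi)$. If $\xi$ vanishes on $[0,s]$ and $a, b \in \mc{F}_s$, then $\II(a \xi b) = a \II(\xi) b$.
\end{Prop}

\begin{proof}
Write a simple element using one partition of $[0,T]$. For $J = (s,t]$, the operator $X_J(h)$ is centered and free from $\mc{F}_s$. So $E_s(a X_J(h) b) = 0$, and terms from different intervals are orthogonal. Within one interval, \eqref{Four} gives
\[
\ip{a X_J(h) b}{a' X_J(h') b'} = |J| \, \ip{a}{a'} \ip{h}{h'} \ip{b}{b'}.
\]
Thus $\II$ is isometric. The two identities are clear for simple $\xi$ and dyadic times, and extend by continuity.

The space $L^2(\mc{F}_T) \ominus L^2(B)$ is spanned by the words $b_0 x_1 b_1 \cdots x_m b_m$, where $m \geq 1$, the $x_i \in \mc{A}_T$ are centered, $b_i \in B$, and $b_1, \dots, b_{m-1}$ are centered. Such a word depends continuously on $x_1 \otimes \dots \otimes x_m$ in the Hilbert space tensor product. By \eqref{Words} we may therefore take the $x_i$ to be products of increments, with all the intervals that occur in the word dyadic and pairwise disjoint. If $(s,t]$ is the latest of them, the word equals $a X_{(s,t]}(h) b$ with $a, b \in \mc{F}_s$. So $\II$ is onto.
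\end{proof}

\subsection{The algebra of jumps}

Let
\[
\mc{N}_t = B(L^2(\mc{F}_t)) \mathbin{\overline{\otimes}} N, \qquad \Psi_t = \operatorname{Tr} \otimes \varphi.
\]
For $a, b \in \mc{F}_t$, let $\omega_{a,b}$ be the rank one operator $c \mapsto \tau(bc) a$. Identifying $a \otimes y \otimes b$ with $\omega_{a,b} \otimes y$, we get
\[
\mc{T}_t = \mc{G}_t \oplus L^2(\mc{N}_t, \Psi_t), \qquad \mc{G}_t = L^2(\mc{F}_t) \otimes K \otimes L^2(\mc{F}_t).
\]
Let $j$ be the projection onto the second summand. We let $\mc{N}_t$ act on $\mc{T}_t$ by left multiplication on the second summand and by zero on $\mc{G}_t$. On the second summand, the left action of $c \in \mc{F}_t$ is that of $c \otimes 1 \in \mc{N}_t$.

For $\xi \in \mc{T}_t$ and $\zeta \in \mc{T}^0_t$, put $\xi \zeta = j(\xi) j(\zeta) \in L^2(\mc{N}_t)$. Then $\mc{T}_t^0$ is a $*$-algebra, with
\begin{gather*}
(a \otimes h \otimes b)(a' \otimes h' \otimes b') = \tau(b a') \, a \otimes h h' \otimes b', \\
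(a \otimes h \otimes b)^* = b^* \otimes h^* \otimes a^*.
\end{gather*}
The next lemma is a form of the free It\^o product rule; compare \cite{AnsIto}. For $n$ fixed, write $D_k = E_{kT2^{-n}} - E_{(k-1)T2^{-n}}$, $1 \leq k \leq 2^n$.

\begin{Lemma}
\label{Lem:QV}
If $\zeta, \eta \in \mc{T}$ are simple, then as $n \to \infty$,
\[
\sum_k D_k \bigl( D_k(\II \zeta) \, D_k(\II \eta) \bigr) \to \II(\zeta \eta) \quad \text{in } L^2.
\]
\end{Lemma}

\begin{proof}
By bilinearity we may take $\zeta = a \otimes h \otimes b$ and $\eta = a' \otimes h' \otimes b'$ on one dyadic interval, and zero elsewhere. Let $J$ be a subinterval of length $\delta = T 2^{-n}$ from the partition, and let $c = b a'$. Applying $X_J(h) X_J(h')$ to $\Omega$ shows that
\[
X_J(h) X_J(h') = X_J(hh') + \delta \ip{h^*}{h'} + W_J, \qquad \|W_J\|_2 = \delta \|h\| \|h'\|.
\]
By freeness, $\|X_J(h) (c - \tau(c)) X_J(h')\|_2 = \delta \|h\| \|h'\| \|c - \tau(c)\|_2$. Hence the term of the sum which corresponds to $J$ is $\tau(c) \, a X_J(hh') b'$, up to an error of norm $O(\delta)$ in the range of $D_k$. The errors are orthogonal, so their sum is $O(\sqrt{\delta})$.
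\end{proof}

To handle null sets we fix some countable data. For dyadic $s$, choose a countable set $F_s$ which generates $\mc{F}_s$, contains $1$, is closed under products and adjoints, and increases with $s$. Choose a countable set $F \subset K \cup (N \cap L^2(N))$ which is closed under products and adjoints, is total in $H$, generates $N$, and contains projections $p_m \uparrow 1$. Let $\mathfrak{Z}_t$ be the span of all $a \otimes h \otimes b$ with $h \in F$ and $a, b \in F_s$ for some dyadic $s < t$.

Then $\mathfrak{Z}_t$ is dense in $\mc{T}_t$, and $j(\mathfrak{Z}_t) \subset \mathfrak{Z}_t$ is a weakly dense $*$-subalgebra of $\mc{N}_t$. It contains projections increasing to $1$, namely $\sum_{i \leq m} a_i \otimes p_m \otimes a_i^*$, where $(a_i)$ is an orthonormal basis of $L^2(\mc{F}_t)$ obtained from $\bigcup_{s<t} F_s$ by the Gram--Schmidt procedure.

For $x \in \mc{F}_T$, let $\xi^x = \II^{-1}(x - E_0 x)$, and define an operator on $L^2(\mc{F}_T) \ominus L^2(B)$ by
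\[
\Delta_n(x) z = \sum_k D_k \bigl( D_k(x) \, D_k(z) \bigr).
\]
This definition uses only the filtration.

\begin{Lemma}
\label{Lem:Jump}
For almost every $t$, the vector $j(\xi^x_t)$ belongs to $\mc{N}_t$. The operators $\Delta_n(x)$ converge weakly to an operator $\Delta(x)$, and
\[
\II^{-1} \Delta(x) \II = \int^\oplus j(\xi^x_t) \, dt.
\]
\end{Lemma}

\begin{proof}
The $D_k$ are orthogonal projections, so $\|\Delta_n(x)\| \leq \max_k \|D_k(x)\| \leq 2\|x\|$. For simple $\zeta, \eta$, traciality and Lemma~\ref{Lem:QV} give
\begin{align*}
\ip{\II \eta}{\Delta_n(x) \II \zeta}
&= \tau \Bigl( x \sum_k D_k \bigl( D_k(\II \zeta) D_k(\II (\eta^*)) \bigr) \Bigr) \\
&\to \ip{\II(\eta \zeta^*)}{x} = \int_0^T \ip{\eta_t}{\xi^x_t \zeta_t} \, dt.
\end{align*}
So the weak limit exists. It commutes with $E_t$ for dyadic $t$, and therefore $\II^{-1} \Delta(x) \II = \int^\oplus A_t \, dt$ for some bounded operators $A_t$. For almost every $t$, we have $A_t \zeta = \xi^x_t \zeta$ for all $\zeta \in \mathfrak{Z}_t$. Then $A_t$ vanishes on $\mc{G}_t$, has range in $L^2(\mc{N}_t)$, and commutes with right multiplication by $j(\mathfrak{Z}_t)$. Hence $A_t \in \mc{N}_t$. Letting $\zeta$ run through projections increasing to $1$, we get $A_t = j(\xi^x_t)$.
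\end{proof}

\subsection{Classification}

\begin{Thm}
\label{Thm:Levy}
The filtrations $\mc{A}(\nn)$ and $\mc{A}(\nn')$ are isomorphic if and only if the types $\nn$ and $\nn'$ are isomorphic. More generally, let $B$ and $B'$ be tracial algebras. If $(B * \mc{A}_t(\nn))$ and $(B' * \mc{A}_t(\nn'))$ are isomorphic on some interval $[s,T]$ with $s < T$, then $\nn$ and $\nn'$ are isomorphic.
\end{Thm}

\begin{proof}
Isomorphic types have the same Fock model. For the converse, shift time and absorb the past into $B$ and $B'$, so that $s = 0$. Let $\theta$ be an isomorphism on $[0,T]$. Primes will refer to the second filtration.

\emph{Step 1: the bimodules.} The unitary $U = (\II')^{-1} \theta \II$ commutes with multiplication by each $\chf_{[0,t]}$. So $U = \int^\oplus U_t \, dt$ for unitaries $U_t: \mc{T}_t \to \mc{T}'_t$. By Proposition~\ref{Prop:Rep}, for almost every $t$,
\begin{equation}
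\label{Bimodular}
U_t(a \xi b) = \theta(a) \, U_t(\xi) \, \theta(b).
\end{equation}
This holds first for $a, b \in \bigcup_{s<t} F_s$, and then for all $a, b \in \mc{F}_t$ by normality.

\emph{Step 2: the jump algebras.} Since $\theta$ is multiplicative and commutes with the $D_k$, we have $\theta \Delta(x) \theta^{-1} = \Delta'(\theta x)$. Also $\xi^{\theta x} = U \xi^x$. Apply Lemma~\ref{Lem:Jump} to the countably many operators $x = a X_{(s,T]}(h) b$ with $a, b \in F_s$ and $h \in F$. For almost every $t$ we obtain
\begin{equation}
\label{Multiplicative}
U_t \, j(\zeta) \, U_t^* = j'(U_t \zeta) \in \mc{N}'_t \qquad (\zeta \in \mathfrak{Z}_t).
\end{equation}
Fix $t > 0$ for which \eqref{Bimodular}, \eqref{Multiplicative}, and the analog of \eqref{Multiplicative} for $\theta^{-1}$ all hold. Then $\Theta(y) = U_t y U_t^*$ is an isomorphism of $\mc{N}_t$ onto $\mc{N}'_t$. The units of these algebras are $j$ and $j'$. So $U_t$ maps $L^2(\mc{N}_t)$ onto $L^2(\mc{N}'_t)$, and $\mc{G}_t$ onto $\mc{G}'_t$.

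As a module over $\mc{F}_t \mathbin{\overline{\otimes}} \mc{F}_t^{op}$ with the trace $\tau \otimes \tau$, the space $\mc{G}_t$ has Murray--von Neumann dimension $d$. By \eqref{Bimodular}, $d = d'$.

By \eqref{Bimodular} again, $\Theta(c \otimes 1) = \theta(c) \otimes 1$ for $c \in \mc{F}_t$. If $p \in j(\mathfrak{Z}_t)$ is a projection, then $\Theta(p) = U_t p$ by \eqref{Multiplicative}. So for positive $y \in \mc{N}_t$,
\[
\Psi'_t(\Theta(p y p)) = \ip{U_t p}{\Theta(y) U_t p} = \ip{p}{y p} = \Psi_t(p y p).
\]
Letting $p \uparrow 1$ gives $\Psi'_t \circ \Theta = \Psi_t$.

\emph{Step 3: removing the matrix factor.} If $N = 0$ then $N' = 0$, so assume $N \neq 0$. Let $e = \omega_{1,1} \otimes 1 \in \mc{N}_t$, let $e' \in \mc{N}'_t$ be defined in the same way, and let $f = \Theta^{-1}(e')$. As algebras with a trace, $e \mc{N}_t e \cong N$ and $f \mc{N}_t f \cong N'$. It remains to show that the projections $e$ and $f$ are equivalent.

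Let $(a_i) \subset \mc{F}_t$ be an orthonormal basis of $L^2(\mc{F}_t)$, and write $a_i$ for $a_i \otimes 1$. The family $(\theta(a_i)^*)$ is an orthonormal basis of $L^2(\mc{F}'_t)$. Hence
\[
\sum_i a_i e a_i^* = 1, \qquad \sum_i a_i^* f a_i = 1.
\]
So for every normal trace $\Phi$ on $\mc{N}_t$, finite or not,
\begin{equation}
\label{Traces}
\Phi(f) = \sum_i \Phi(f a_i e a_i^* f) = \sum_i \Phi(e a_i^* f a_i e) = \Phi(e).
\end{equation}
Both projections have central support $1$. After cutting by a central projection and using symmetry, we may assume that $e$ is equivalent to some $e_1 \leq f$, and that $e$ is either finite or properly infinite. In the first case there is a faithful normal trace which is finite on $e$, and \eqref{Traces} gives $e_1 = f$. In the second case $e$ is equivalent to $1$, because the predual is separable, and hence to $f$.
\end{proof}

A bounded self-adjoint free L\'evy process has a semicircular variance $v \geq 0$ and a compactly supported L\'evy measure $\rho$ on $\mf{R} \setminus \{0\}$. Its free cumulants at time $1$ are $r_2 = v + \int x^2 \, d\rho$ and $r_n = \int x^n \, d\rho$ for $n \geq 3$.

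\begin{Cor}
\label{Cor:Scalar}
Two bounded self-adjoint free L\'evy processes generate isomorphic filtrations if and only if all of the following hold.
\begin{enumerate}
\item Both or neither have a semicircular part.
\item The atoms of their L\'evy measures have the same masses, counted with multiplicity.
\item The continuous parts of their L\'evy measures have the same total mass.
\end{enumerate}
\end{Cor}

\begin{proof}
Take $N = L^\infty(\rho)$, with $d = 1$ if $v > 0$ and $d = 0$ otherwise. Up to a drift, the process has the joint distribution of $X_{(0,t]}(h)$, where $h = (\sqrt{v}, x)$. By Lemma~\ref{Lem:QV}, the algebra it generates up to time $t$ contains $X_J(h^m)$ for all $m \geq 2$ and dyadic $J \subset (0,t]$. The functions $x^m$, $m \geq 2$, are total in $L^2(\rho)$. A bounded operator in the $L^2$-closure of a von Neumann subalgebra belongs to that subalgebra. So the algebra contains $X_J(0,y)$ for all $y \in N \cap L^2(N)$, and then also the semicircular part. Thus the process generates $\mc{A}(d, L^\infty(\rho), \rho)$. Conditions (2) and (3) classify $\sigma$-finite standard measure spaces, so Theorem~\ref{Thm:Levy} applies.
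\end{proof}

The same identification of the filtration holds for unbounded processes \cite[Section 8]{Yang}, and the corollary extends to them.

\begin{Ex}[Free Meixner processes]
Apart from the semicircular and Poisson cases, the free Meixner processes of \cite{Ans} have a parameter $a \geq 0$. They have $v = 0$ and $\rho(dx) = x^{-2} \sigma_{2a,1}(dx)$, where $\sigma_{2a,1}$ is the semicircle law with mean $2a$ and variance $1$. The mass of $\rho$ is infinite for $a \leq 1$, and equals
\[
\frac{a - \sqrt{a^2 - 1}}{2 \sqrt{a^2 - 1}}
\]
for $a > 1$. So the free gamma process and all the free continuous binomial processes generate one filtration, while the free negative binomial processes generate pairwise non-isomorphic ones. Up to a linear change of time there are exactly four free Meixner filtrations.
\end{Ex}

\section{Dimension}

In this section and the next, $\mc{A}$ is the Brownian filtration of dimension one. Classically, a Brownian filtration can be immersed only in one of equal or larger dimension. The free situation resembles that of subgroups of free groups, and the construction below is modeled on the usual basis of the kernel of a homomorphism $\mf{F}_2 \to \mf{Z}$.

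\begin{Thm}
\label{Thm:Immersion}
The free Brownian filtrations of dimensions $1, 2, \dots, \infty$ are pairwise non-isomorphic, but each of them can be immersed in every other.
\end{Thm}

\begin{proof}
The first assertion is part of Theorem~\ref{Thm:Levy}. For the second, it suffices to immerse dimension $\infty$ in dimension one.

We begin with an observation. Let $B \subset \mc{A}_t$ be a subalgebra, and let $u \in \mc{A}_t$ be a unitary such that
\begin{equation}
\label{Orthogonal}
\tau(b u^i) = 0 \qquad (b \in B, \ i \neq 0).
\end{equation}
For $J \subset (t, \infty)$ and $i \geq 0$, put $Y^i_J = u^i S_J u^{-i}$. The expectation $E_t$ of a word in $\mc{A}_t$ and the $S_J$ is a sum over noncrossing pairings. Each term is evaluated by repeatedly replacing $S_J a S_{J'}$ with $|J \cap J'| \tau(a)$. For $b \in B$, this rule replaces $Y^i_J b Y^l_{J'}$ with
\[
|J \cap J'| \, \tau(u^{-i} b u^l) \, u^{i-l} = \delta_{il} \, |J \cap J'| \, \tau(b).
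\]
Consequently the $Y^i$, $i \geq 0$, are free Brownian motions which are free from each other and from $B$. Moreover, $E_t$ maps the algebra they generate with $B$ into $B$.

Now let $t_k = 2^k$ for $k \in \mf{Z}$, and choose Haar unitaries $u_k \in \mc{A}_{(t_{k-1}, t_k]}$. For $J \subset (t_k, t_{k+1}]$, put $Y^i_J = u_k^i S_J u_k^{-i}$. For $m \leq k$, let $B_{m,k}$ be generated by these increments with $i \geq 1$ and $J \subset (t_m, t_k]$.

We claim that $B_{m,k}$ and $u_k$ satisfy \eqref{Orthogonal}. This is clear for $k = m$. If it holds for $k$, the observation shows that the increments of $Y^0 = S$ on $(t_k, t_{k+1}]$ are free from $B_{m,k+1}$. Hence $u_{k+1}$ is free from $B_{m,k+1}$, and the claim holds for $k + 1$.

Let $m \to -\infty$. We find that the $Y^i$, $i \geq 1$, are free Brownian motions on $\mf{R}_+$, free from each other. Their filtration $\mc{B}$ is such that $\mc{B}_{t_k}$ and $u_k$ satisfy \eqref{Orthogonal}, so $E_{t_k}(\mc{B}_{t_{k+1}}) \subset \mc{B}_{t_k}$. For $t \in [t_k, t_{k+1}]$ and $b \in \mc{B}_t$ it follows that
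\[
\tau(b u_k^i) = \tau(E_{t_k}(b) u_k^i) = 0 \qquad (i \neq 0).
\]
The observation at time $t$ now gives $E_t(\mc{B}_{t_{k+1}}) \subset \mc{B}_t$. Iterating, $E_t(\mc{B}_\infty) \subset \mc{B}_t$. Thus $\mc{B}$ is immersed in $\mc{A}$.
\end{proof}

Compression, which produced the interpolated free group factors \cite{Dyk,Rad}, also applies to filtrations. Here the parameter does not collapse.

\begin{Prop}
\label{Prop:Real}
For real $r \geq 1$, let $B$ be the algebra generated by a projection $p$ of trace $r^{-1/2}$, and let $\mc{C}^r_t = p (B * \mc{A}_t) p$. Then $\mc{C}^r_0 = \mf{C}$, and $\mc{C}^r_t \cong \LF$ for $t > 0$. The filtrations $\mc{C}^r$ are pairwise non-isomorphic, and $\mc{C}^r$ is not Brownian if $r$ is not an integer.
\end{Prop}

\begin{proof}
The algebras are identified by the free product and compression formulas of \cite{Dyk93,Dyk,Rad}. Let $\mc{F}_t = B * \mc{A}_t$. Up to the normalization of the trace, $\II$ restricts to a unitary from $\int^\oplus p \mc{T}_t p \, dt$ onto $L^2(\mc{C}^r_T) \ominus \mf{C}$, with the properties listed in Proposition~\ref{Prop:Rep}. The fiber $p L^2(\mc{F}_t) \otimes L^2(\mc{F}_t) p$ has dimension $\tau(p)^{-2} = r$ over $\mc{C}^r_t \mathbin{\overline{\otimes}} (\mc{C}^r_t)^{op}$. By Step 1 of the proof of Theorem~\ref{Thm:Levy}, this dimension is preserved by isomorphisms.
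\end{proof}

\section{Liberation and amenability}

For $0 < s \leq t$, let $g_{t,s}$ be the solution of
\[
d g_{t,s} = \frac{i}{\sqrt{t}} \, dS_t \, g_{t,s} - \frac{1}{2t} \, g_{t,s} \, dt, \qquad g_{s,s} = 1.
\]
This is Biane's free unitary Brownian motion \cite{Bia} at time $\log(t/s)$. We use only the following properties: $g_{t,s}$ is a unitary in $\mc{A}_{(s,t]}$, $g_{t,s} g_{s,r} = g_{t,r}$, and $\tau(g_{t,s}) = \sqrt{s/t}$. Put $g_{s,t} = g_{t,s}^*$. By \eqref{Four}, if $b, c$ are free from $g = g_{t,s}$ then
\begin{equation}
\label{Mix}
\tau(g b g^* c) = \frac{s}{t} \, \tau(bc) + \Bigl( 1 - \frac{s}{t} \Bigr) \tau(b) \tau(c).
\end{equation}

\begin{Defn}
Let $P$ be a tracial algebra. Inside $P * \mc{A}_\infty$, for $t > 0$ and $x \in P$, put
\[
\pi_t(x) = g_{t,1} x g_{t,1}^*, \qquad P_t = \pi_t(P), \qquad \mc{F}^P_t = P_t \vee \mc{A}_t.
\]
With $\mc{F}^P_0 = \mf{C}$, we call $\mc{F}^P$ the \emph{liberation filtration} of $P$.
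\end{Defn}

The process $Z_t = \pi_t(x)$ solves
\[
dZ_t = i t^{-1/2} [dS_t, Z_t] - t^{-1} (Z_t - \tau(Z_t)) \, dt.
\]
In the time $\log t$, it is a stationary solution of an autonomous linear equation. The filtration $\mc{F}^P$ is generated by these solutions and their driving noise.

\begin{Prop}
\label{Prop:Basic}
Write $\mc{F} = \mc{F}^P$.
\begin{enumerate}
\item For $0 < s < t$, we have $\mc{F}_s = P_s * \mc{A}_s$ and $\mc{F}_t = \mc{F}_s * \mc{A}_{(s,t]}$. These algebras are $\mathrm{II}_1$ factors.
\item $\bigcap_{t > 0} \mc{F}_t = \mf{C}$.
\item Every $x \in L^2(\mc{F}_T)$ is the sum of $\tau(x)$ and the stochastic integral against $S$ of a unique adapted square-integrable biprocess.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The algebra $P_s$ is the conjugate of $P$ by a unitary in $\mc{A}_\infty$, so it is free from $\mc{A}_\infty$. Since $P_t = g_{t,s} P_s g_{t,s}^*$, we have $P_t \vee \mc{A}_{(s,t]} = P_s \vee \mc{A}_{(s,t]}$. This gives the decompositions. Factoriality follows from (A), applied to $\mc{A}_s$.

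(2) As $r \downarrow 0$, the algebras $P_r \vee \mc{A}_{(r,\infty)}$ increase and generate $\mc{F}_\infty$. For $z$ in one of them, $x = E_r z$ lies in $P_r$. For $s < r$ we can write $x = g_{r,s} b g_{r,s}^*$ with $b \in P_s$. By \eqref{Mix},
\[
E_s z - \tau(z) = \frac{s}{r} \bigl( b - \tau(b) \bigr).
\]
By density, $E_s z \to \tau(z)$ in $L^2$ as $s \to 0$, for every $z$.

(3) By (1), Proposition~\ref{Prop:Rep} represents $x - E_s x$ as an integral over $(s,T]$. The integrands for different $s$ agree by uniqueness, and (2) lets us pass to the limit $s \to 0$.
\end{proof}

\begin{Thm}
\label{Thm:Liberation}
\textup{(a)} For a tracial algebra $P$, the following are equivalent.
\begin{enumerate}
\item $P$ is amenable.
\item $\mc{F}^P$ is generated by a free Brownian motion of dimension one.
\item $\mc{F}^P$ can be immersed in some free L\'evy filtration.
\item There are times $t_n \downarrow 0$, tracial algebras $C_k$, and an embedding of $\mc{F}^P_{t_0}$ into $*_{k \geq 0} C_k$ which maps $\mc{F}^P_{t_n}$ into $*_{k \geq n} C_k$ for every $n$.
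\end{enumerate}
\textup{(b)} Let $P$ and $Q$ be tracial factors. Then $\mc{F}^P$ and $\mc{F}^Q$ are isomorphic if and only if both factors are amenable or $P \cong Q$.
\end{Thm}

We prepare the two directions separately.

\subsection{Changing the driving motion}

Let $\mc{F} = \mc{F}^P$ and $0 < s < r$. A \emph{frame} on $(s,r]$ is a process given by a partition $s = s_0 < \dots < s_n = r$, unitaries $a_k \in \mc{F}_{s_k}$, and the increments
\[
Y_J = a_k S_J a_k^* \qquad (J \subset (s_k, s_{k+1}]).
\]
Such rotations also appear in \cite{AS}. By Proposition~\ref{Prop:Basic}(1), $Y$ is a free Brownian motion whose increments after time $t$ are free from $\mc{F}_t$. Writing $\mc{Y}_J$ for the algebra of its increments in $J$, we have
\begin{equation}
\label{Frame}
\mc{F}_{t'} = \mc{F}_t \vee \mc{Y}_{(t,t']} \qquad (s \leq t \leq t' \leq r).
\end{equation}
The process $S$ is itself a frame, and frames on adjacent intervals can be concatenated.

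We will use the following fact twice. Let $W$ be a subalgebra, and let $x$ be a polynomial in $x_1, \dots, x_m$ and elements of $W$. If each $x_i$ is sufficiently $L^2$-close to $W$, then so is $x$. Indeed, replace $x_i$ by $E_W x_i$, whose operator norm is no larger.

The next lemma rests on a coupling, as do the classical arguments of \cite{ES1,Arn}.

\begin{Lemma}
\label{Lem:Coupling}
Suppose $P$ is amenable. For every $r > 0$, finite set $G \subset \mc{F}_r$ and $\eps > 0$, there are $s \in (0,r)$ and a frame $Y$ on $(s,r]$ such that each element of $G$ is within $L^2$-distance $\eps$ of $\mc{Y}_{(s,r]}$.
\end{Lemma}

\begin{proof}
The elements of $G$ can be approximated by polynomials in $P_{r'}$ and $\mc{A}_{(r',r]}$, for small $r' > 0$. Taking $Y = S$ on $(r',r]$, we reduce to the case $G \subset P_r$. By Connes' theorem we may then assume that $G \subset \pi_r(D)$, for a finite-dimensional unital subalgebra $D \subset P$.

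Fix $\delta \in (0,1)$ and an integer $n \geq 8/\delta^2$. Put
\[
\eta = \delta^2/16, \qquad s_k = \eta^{n-k} r \quad (0 \leq k \leq n), \qquad s = s_0/2.
\]
Let $Y = S$ on $(s, s_0]$. Choose a unital embedding $\iota$ of $D$ into the $\mathrm{II}_1$ factor $\mc{Y}_{(s,s_0]}$. The two embeddings $\iota$ and $\pi_{s_0}$ of $D$ into the factor $\mc{F}_{s_0}$ are conjugate by a unitary $w \in \mc{F}_{s_0}$. So the unitaries $u_k = g_{s_k,s_0} w \in \mc{F}_{s_k}$ satisfy
\[
\pi_{s_k}(x) = u_k \iota(x) u_k^* \qquad (x \in D).
\]

We construct $Y$ on $(s, s_k]$ and unitaries $v_k \in \mc{Y}_{(s,s_k]}$ by induction, starting from $v_0 = 1$. Given $v_k$, multiply it by a scalar of modulus one so that $y = u_k v_k^*$ has trace $\rho_k \geq 0$. Let $b \in \mc{F}_{s_k}$ be the square root of the unitary $y$ given by $e^{i\alpha} \mapsto e^{i\alpha/2}$, $\alpha \in (-\pi, \pi]$. Since $\cos(\alpha/2) \geq (1 + \cos \alpha)/2$, we have
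\[
|\tau(b)| \geq (1 + \rho_k)/2.
\]
On $(s_k, s_{k+1}]$ put $Y_J = b^* S_J b$, and write $g = g_{s_{k+1}, s_k}$. Then $b^* g b \in \mc{Y}_{(s_k, s_{k+1}]}$, and we set $v_{k+1} = b^* g b \, v_k$. Now
\[
u_{k+1} v_{k+1}^* = g \, y \, b^* g^* b = g \, b \, g^* b.
\]
By \eqref{Mix}, this has trace $\eta \tau(b^2) + (1 - \eta) \tau(b)^2$. Therefore
\[
\rho_{k+1} \geq \frac{(1 + \rho_k)^2}{4} - 2 \eta = \rho_k + \frac{(1 - \rho_k)^2}{4} - \frac{\delta^2}{8}.
\]
If $\rho_k \leq 1 - \delta$, this gives $\rho_{k+1} \geq \rho_k + \delta^2/8$. The lower bound is increasing in $\rho_k$, so $\rho_k \geq 1 - \delta$ implies $\rho_{k+1} \geq 1 - \delta$. Hence $\rho_n \geq 1 - \delta$, which means that $\|u_n - v_n\|_2^2 \leq 2\delta$. For $x \in D$, the element $v_n \iota(x) v_n^*$ of $\mc{Y}_{(s,r]}$ is then within $2 \sqrt{2\delta} \, \|x\|$ of $\pi_r(x)$. Choose $\delta$ small.
\end{proof}

\subsection{The obstruction}

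The passage from approximate intertwiners to amenability in the next lemma follows the method of \cite{Con,OP}.

\begin{Lemma}
\label{Lem:Obstruction}
Let $B, Q \subset M$ be tracial algebras. Suppose that for each $n$ there is a decomposition $M = M_n *_B L_n$, where the algebras $L_n$ increase and generate $M$. Suppose also that $w_n Q w_n^* \subset M_n$ for some unitaries $w_n \in M$. Then $Q$ is amenable relative to $B$.
\end{Lemma}

\begin{proof}
Let $\alpha_1, \alpha_2$ be the two embeddings of $M$ into $\widetilde{M} = M *_B M$. The algebras $\alpha_2(M_n)$ and $\alpha_1(L_n)$ are free over $B$. So there is an embedding $\gamma_n: M \to \widetilde{M}$ which equals $\alpha_2$ on $M_n$ and $\alpha_1$ on $L_n$. For $x \in M$,
\[
\|\gamma_n(x) - \alpha_1(x)\|_2 \leq 2 \|x - E_{L_n} x\|_2 \to 0.
\]
Put $v_n = \alpha_2(w_n)^* \gamma_n(w_n)$. For $x \in Q$ we have $v_n \gamma_n(x) v_n^* = \alpha_2(x)$, and hence
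\begin{equation}
\label{Intertwiner}
\|\alpha_2(x) v_n - v_n \alpha_1(x)\|_2 \to 0.
\end{equation}

Let $M$ act on $L^2(\widetilde{M})$ on the left through $\alpha_2$ and on the right through $\alpha_1$. This bimodule is $L^2(M) \otimes_B \mc{K}$, where $\mc{K}$ is the closed span of $B$ and the reduced words that begin with a letter from $\alpha_1(M)$. So the left action extends to $\langle M, e_B \rangle$, and still commutes with the right action. Consider the states $A \mapsto \ip{v_n}{A v_n}$ on $\langle M, e_B \rangle$. They restrict to $\tau$ on $M$, because $v_n$ is unitary. By \eqref{Intertwiner}, they are asymptotically invariant under conjugation by each unitary of $Q$. Any weak$^*$ limit point is the required state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Liberation}]
(1) $\Rightarrow$ (2). Let $r_0 = 1$, and let $Y = S$ after time $1$. We choose times $r_n \downarrow 0$ and frames on the intervals $(r_{n+1}, r_n]$ by induction. As soon as $r_m$ is chosen, fix an $L^2$-dense sequence $(x_{m,i})_{i \geq 0}$ in $\mc{F}_{r_m}$.

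Suppose $Y$ has been defined after time $r_n$. By \eqref{Frame}, each $x_{m,i}$ with $m, i \leq n$ is within $2^{-n}$ of a polynomial in $\mc{Y}_{(r_n, r_m]}$ and a finite set $G \subset \mc{F}_{r_n}$. Apply Lemma~\ref{Lem:Coupling} to $G$, with $\eps$ small enough. We obtain $r_{n+1}$ and a frame on $(r_{n+1}, r_n]$ such that each of these $x_{m,i}$ is within $2^{1-n}$ of $\mc{Y}_{(r_{n+1}, r_m]}$. Extending the frame by $S$ if necessary, we may take $r_{n+1} < r_n/2$.

The increments $Y_{(s,t]}$ converge in norm as $s \to 0$, and define a free Brownian motion adapted to $\mc{F}$. By construction $\mc{F}_{r_m} = \mc{Y}_{(0,r_m]}$ for all $m$. Then \eqref{Frame} gives $\mc{F}_t = \mc{Y}_{(0,t]}$ for all $t$.

(2) $\Rightarrow$ (3) is trivial. For (3) $\Rightarrow$ (4), take any $t_n \downarrow 0$, and let $C_k$ be the algebra of increments of the L\'evy noise on $(t_{k+1}, t_k]$.

(4) $\Rightarrow$ (1). Regard $\mc{F}_{t_0}$ as a subalgebra of $M = *_{k \geq 0} C_k$. The unitary $g_{t_n, t_0}$ conjugates $P_{t_0}$ onto $P_{t_n}$, which lies in $M_n = *_{k \geq n} C_k$. Apply Lemma~\ref{Lem:Obstruction} with $B = \mf{C}$ and $L_n = *_{k < n} C_k$.

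(b) The conditions are sufficient, by (a) and by the definition of $\mc{F}^P$. Conversely, suppose that $\theta$ is an isomorphism of $\mc{F}^Q$ onto $\mc{F}^P$ and that $Q$ is not amenable. Let $M = \mc{F}^P_1$, and identify $Q$ with $\theta(Q)$. Then
\[
M = P * \mc{A}_1 = Q * \theta(\mc{A}_1).
\]
In particular $Q' \cap M = \mf{C}$ by (A).

For $s < 1$ we have $M = P_s * \mc{A}_s * \mc{A}_{(s,1]}$. So $M = \mc{F}^P_s *_{P_s} L_s$, where
\[
L_s = P_s \vee \mc{A}_{(s,1]} = P \vee \mc{A}_{(s,1]}.
\]
Conjugating by $g_{1,s} \in L_s$ gives $M = M_s *_P L_s$, with $M_s = g_{1,s} \mc{F}^P_s g_{1,s}^*$. The $L_s$ increase and generate $M$ as $s \downarrow 0$. On the other hand, $Q$ is unitarily conjugate in $M$ to $\theta(Q_s) \subset \mc{F}^P_s$, and hence to a subalgebra of $M_s$. By Lemma~\ref{Lem:Obstruction}, $Q$ is amenable relative to $P$. By (B), $Q \prec P$.

The rest is a standard consequence of (A). Let $q, p, \psi, v$ be as in the definition of $Q \prec P$. The algebras $qQq$ and $\psi(qQq)$ are diffuse. Since $v^* v$ commutes with the first and $v v^*$ with the second, (A) gives $v^* v = q$ and $v v^* \in P$. Hence $v Q v^* = \psi(qQq) v v^* \subset P$, and $P$ is a $\mathrm{II}_1$ factor.

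Shrinking $q$, assume that $\tau(q) = 1/n$. Choose partial isometries $q_1, \dots, q_n \in Q$ with initial projection $q$, and $p_1, \dots, p_n \in P$ with initial projection $v v^*$, such that $\sum q_i q_i^* = \sum p_i p_i^* = 1$. Then $u = \sum p_i v q_i^*$ is a unitary with $u Q u^* \subset P$.

In particular $P$ is not amenable. By symmetry, $u' P u'^* \subset Q$ for some unitary $u' \in M$. For $w = u u'$ we get
\[
w P w^* \subset u Q u^* \subset P.
\]
By (A), $w \in P$. So both inclusions are equalities, and $P \cong Q$.
\end{proof}

\subsection{The lacunary theorem}

Consider a decreasing sequence of $\sigma$-fields with trivial intersection, each having a non-atomic independent complement in the preceding one. Vershik's lacunary isomorphism theorem \cite{Ver,ES2} says that some subsequence is the tail filtration of a sequence of independent random variables. The free analog is false.

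\begin{Cor}
\label{Cor:Lacunary}
Let $P = \LF$.
\begin{enumerate}
\item The filtration $\mc{F}^P$ has trivial germ at zero, has the martingale representation property with respect to one free Brownian motion, and is isomorphic to the Brownian filtration on $[s, \infty)$ for every $s > 0$. It cannot be immersed in any free L\'evy filtration.
\item The factors $M_n = \mc{F}^P_{2^{-n}}$ are isomorphic to $\LF$, have trivial intersection, and satisfy $M_n = M_{n+1} * B_n$ with $B_n \cong \LF$. No subsequence has the form $M_{n_k} = *_{i \geq k} C_i$ for a free family $(C_i)$.
\end{enumerate}
\end{Cor}

\begin{proof}
We have $\mc{F}^P_s \cong \LF * \LF \cong \mc{A}_s$. By Proposition~\ref{Prop:Basic}(1), this isomorphism extends to one on $[s, \infty)$ which fixes the later increments of $S$. The remaining assertions follow from Proposition~\ref{Prop:Basic} and Theorem~\ref{Thm:Liberation}(a), since $P$ is not amenable.
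\end{proof}

\begin{Remark}
By Theorem~\ref{Thm:Liberation}(b), classifying all filtrations that have the representation property with respect to one free Brownian motion is at least as hard as classifying all non-amenable $\mathrm{II}_1$ factors. We do not claim an intrinsic characterization of the Brownian ones among them. In particular, we do not know whether such a filtration must be Brownian whenever it can be immersed in a Brownian filtration. Theorem~\ref{Thm:Liberation}(a) proves this for liberation filtrations.
\end{Remark}

\end{document}
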